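\documentclass[letterpaper]{article}
\usepackage[margin=1.35in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hoh}{\mathrm{H}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A reconstruction theorem for the group algebra of $\PSL_n(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
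Using a theorem of Weiss and a $p$-adic Casimir operator, we show that for $n\geq 3$ every group
basis of the group algebra of $\PSL_n(\ZZ)$ can be conjugated into $\PSL_n(\ZZ_p)$ for a suitable
prime $p$. With the help of Hochschild homology, we deduce that $\PSL_n(\ZZ)$ is determined among
all groups by its group algebra over any field of characteristic zero.

\paragraph{Mathematics Subject Classification 2020}
Primary: 16S34, 20C07. Secondary: 22E40, 20H05, 16E40.
\end{abstract}

\section{Introduction}

A group $\Gamma$ can be read off from the Hopf algebra $k[\Gamma]$ as the set of group-like
elements. The isomorphism problem, which goes back to Higman, asks when the algebra structure alone
is enough. Often it is not: the groups $\ZZ/4$ and $(\ZZ/2)^2$ have the same complex group algebra,
and therefore so do their free products with $\ZZ/3$. For lattices of higher rank one expects the
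opposite behavior. The best known form of this expectation is the rigidity problem of
Connes~\cite{connes}, whose standard test case asks whether $\PSL_n(\ZZ)$, $n\geq 3$, is determined
by its von Neumann algebra. Here $\PSL_n(\ZZ)$ is the quotient of $\SL_n(\ZZ)$ by its center, so it
is $\SL_n(\ZZ)$ itself when $n$ is odd.

Our main result solves the isomorphism problem for these groups. It is the purely algebraic
counterpart of the statement that Connes's problem asks for.

\begin{theorem}[The isomorphism problem for $\PSL_n(\ZZ)$]\label{thm:main}
Let $n\geq 3$, let $k$ be a field of characteristic zero, and let $\Lambda$ be any group. If
$k[\Lambda]$ and $k[\PSL_n(\ZZ)]$ are isomorphic as $k$-algebras, then $\Lambda\cong\PSL_n(\ZZ)$.
In particular, $\PSL_n(\ZZ)$ is determined by its integral group ring.
\end{theorem}

There is a companion result for subgroups of finite index: a group having the same group algebra
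as such a subgroup is again isomorphic to a subgroup of finite index in $\PSL_n(\ZZ)$
(Theorem~\ref{thm:arithmetic}).

For finite groups, the integral isomorphism problem has a positive answer for nilpotent groups, by
Roggenkamp and Scott~\cite{roggenkamp-scott} (see also Weiss~\cite{weiss}), and a negative answer
in general, by Hertweck~\cite{hertweck}. A survey is given in~\cite{jespers}. For infinite groups
the classical method is to show that all units are trivial. It applies to locally indicable
groups~\cite{higman}, to left orderable groups, and to hyperbolic groups of large injectivity
radius (see~\cite{avramidi-delzant}). That method is not available here. Torsion produces many
non-trivial units in $\ZZ[\PSL_n(\ZZ)]$, and no subgroup of finite index is left
orderable~\cite{witte}. Groups determined by their von Neumann algebras were found by Ioana, Popa
and Vaes~\cite{ipv}, and examples with property (T) by Chifan, Ioana, Osin and Sun~\cite{cios}, but
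these are wreath products or close relatives of them. To our knowledge Theorem~\ref{thm:main} was
not known for any $n\geq 3$, even for integral group rings.

The argument falls into three parts. First, we pass to $p$-adic coefficients and show that a unit
of the completed group algebra conjugates $\Lambda$ into $\PSL_n(\ZZ_p)$. Weiss's theorem on
permutation lattices gives this once $\Lambda$ is known to have finite image in the group algebra
of each congruence quotient. We prove that finiteness by showing that a Casimir operator attached
to $\Lambda$ is a distribution supported at the identity. Second, we compare the two decompositions
of Hochschild homology by conjugacy classes. Degree zero shows that $\Lambda$ is conjugate into
$\PSL_n(\ZZ)$, and higher degrees supply enough commuting unipotent elements to force the index to
be finite. Third, we show that a subgroup of finite index in which every characteristic polynomial
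occurs is the whole group.

Two other approaches suggest themselves. Bekka~\cite{bekka} classified the representations of
$\PSL_n(\ZZ)$ that generate finite factors. Applied to a $*$-isomorphism of complex group algebras,
his theorem leads to an isomorphism of von Neumann algebras, and so back to Connes's problem. One
might instead try to recover the profinite completion from the finite dimensional modules. But as
far as we know it is open whether $\PSL_n(\ZZ)$ is determined by its profinite completion among
finitely generated residually finite groups. Hochschild homology is what lets us return from a
completion to the discrete group.

\section{Background on $p$-adic groups}

We collect here the results needed for the first part of the proof. For the basic theory of
$p$-adic Lie groups, including the fact that continuous homomorphisms are analytic,
see~\cite{ddms}.

Throughout, $n\geq 3$ and $p$ is an odd prime. We let $E$ be a finite extension of $\QQ_p$, with
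ring of integers $\OO$ and residue field $F$. Write $\Gamma(M)$ for the kernel of
$\SL_n(\ZZ)\to\SL_n(\ZZ/M)$; for $M\geq 3$ we also view it as a subgroup of $\PSL_n(\ZZ)$. For
$r\geq1$, write $N_r$ for the kernel of $\SL_n(\ZZ_p)\to\SL_n(\ZZ/p^r)$.

\begin{theorem}[The congruence subgroup property~\cite{bms}]\label{thm:csp}
Every subgroup of finite index in $\SL_n(\ZZ)$ contains some $\Gamma(M)$.
\end{theorem}

\begin{theorem}[Lazard~\cite{lazard}; see {\cite[Interlude A]{ddms}}]\label{thm:lazard}
Let $G$ be a finitely generated group and let $I$ be the augmentation ideal of $F[G]$. The pro-$p$
completion of $G$ is a $p$-adic Lie group if and only if $\dim_F F[G]/I^m$ is bounded by a
polynomial in $m$.
\end{theorem}

\begin{theorem}[Weiss~\cite{weiss}; see~\cite{msz} for general $\OO$]\label{thm:weiss}
Let $G$ be a finite $p$-group with a normal subgroup $N$, and let $A$ be an $\OO[G]$-lattice.
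Suppose that $A$ is free over $\OO[N]$ and that $A^N$ has an $\OO$-basis permuted by $G/N$. Then
$A$ has an $\OO$-basis permuted by $G$.
\end{theorem}

\begin{lemma}\label{lem:semisimple}
\begin{enumerate}
\item If $M=p^rM'$ with $r\geq 1$ and $p\nmid M'$, then the pro-$p$ completion of $\Gamma(M)$ is
$N_r$.
\item Every continuous finite dimensional $E$-representation of a compact $p$-adic Lie group with
semisimple Lie algebra is semisimple.
\item If $\Gamma$ has finite index in $\PSL_n(\ZZ)$, then every finite dimensional
$E$-representation of $\Gamma$ that preserves an $\OO$-lattice is semisimple.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:csp}, the profinite completion of $\Gamma(M)$ is the product over all primes
$\ell$ of the kernels of $\SL_n(\ZZ_\ell)\to\SL_n(\ZZ_\ell/M)$. For $\ell\neq p$ this kernel is
topologically generated by pro-$\ell$ subgroups, so it has no non-trivial pro-$p$ quotient. This
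proves (1).

In (2), Weyl's theorem gives a projection onto any subrepresentation that commutes with the Lie
algebra, and hence with an open subgroup. Now average it over the finitely many cosets.

In (3), some $\Gamma(M)\subseteq\Gamma$ with $p\mid M$ maps into a pro-$p$ subgroup of
$\GL_m(\OO)$. It acts semisimply by (1) and (2), and we average once more.
\end{proof}

\section{Completions of group bases}\label{sec:bases}

Fix a subgroup $\Gamma$ of finite index in $\PSL_n(\ZZ)$, and fix $M\geq 3$ with
$\Gamma(M)\subseteq\Gamma$. A group $\Lambda$ whose group algebra over a non-zero commutative ring
is isomorphic to that of $\Gamma$ is finitely generated, since it is generated by the supports of
finitely many algebra generators.

\begin{definition}
A group basis of $\OO[\Gamma]$ is a group of units of augmentation $1$ which is an $\OO$-basis of
$\OO[\Gamma]$.
\end{definition}

\begin{proposition}\label{prop:spread}
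Suppose that $k[\Lambda]\cong k[\Gamma]$ as algebras over a field $k$ of characteristic zero. Then
there are a prime $p\nmid 2M$ with $p\equiv -1\pmod n$ and a finite extension $E$ of $\QQ_p$ such
that $\Lambda$ is isomorphic to a group basis of $\OO[\Gamma]$.
\end{proposition}
\begin{proof}
Both groups are finitely generated, so the isomorphism and its inverse are defined over a finitely
generated subring $R\subseteq k$. By the Nullstellensatz, $R$ maps to a number field, and its image
is integral at all but finitely many primes. Using Dirichlet's theorem we find $p$ as in the
statement, together with a homomorphism $R\to\OO$. Base change gives an isomorphism
$\varphi:\OO[\Lambda]\to\OO[\Gamma]$. If $\varepsilon$ is the augmentation, the elements
$\varepsilon(\varphi(\lambda))^{-1}\varphi(\lambda)$ form the required group basis.
\end{proof}

From now on we fix such $p$ and $E$, and a group basis $\Lambda\subseteq\OO[\Gamma]$. Since
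$\gcd(n,p-1)=\gcd(n,2)$, the groups $\SL_n(\ZZ)$ and $\SL_n(\ZZ_p)$ have the same center
$\mu\subseteq\{\pm1\}$. Put
\[
K=\PSL_n(\ZZ_p):=\SL_n(\ZZ_p)/\mu,\qquad Q_r=K/N_r,\qquad \Omega=\varprojlim_r\OO[Q_r].
\]
Every $g\neq 1$ in $K$ acts non-trivially on the Lie algebra of $K$. As $p\nmid M$, the group
$\Gamma$ is dense in $K$, and $\OO[\Gamma]$ is a dense subring of the compact ring $\Omega$. Let $J$
be the kernel of $\Omega\to F[Q_1]$. Its image in each of the rings $(\OO/p^s)[Q_r]$ is nilpotent,
so $1+J$ is an open normal pro-$p$ subgroup of $\Omega^\times$.

\begin{proposition}\label{prop:analytic}
The closure $L$ of $\Lambda$ in $\Omega^\times$ is a compact $p$-adic Lie group, and its Lie algebra
$\mathfrak l$ is perfect.
\end{proposition}
\begin{proof}
The subgroup $\Lambda_1=\Lambda\cap(1+J)$ is normal of finite index in $\Lambda$. Let
$A=F[\Lambda]=F[\Gamma]$, and let $\mathfrak a$ be the kernel of $A\to F[\Lambda/\Lambda_1]$. By
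Theorem~\ref{thm:csp}, the kernel of $\Gamma\to(A/\mathfrak a)^\times$ contains $\Gamma(M')$ for
some multiple $M'$ of $pM$. So $\mathfrak a$ contains the kernel $\mathfrak b$ of
$A\to F[\Gamma/\Gamma(M')]$. Writing $I$ for augmentation ideals, we get
\[
\dim F[\Lambda_1]/I^m\leq\dim A/\mathfrak a^m\leq\dim A/\mathfrak b^m
=[\Gamma:\Gamma(M')]\,\dim F[\Gamma(M')]/I^m .
\]
The right side is polynomially bounded, by Lemma~\ref{lem:semisimple}(1) and
Theorem~\ref{thm:lazard}. Hence the pro-$p$ completion of $\Lambda_1$ is a $p$-adic Lie group. The
closure of $\Lambda_1$ in $1+J$ is a quotient of it and is open in $L$, which proves the first
claim.

If $\mathfrak l$ were not perfect, an open normal subgroup of $L$ would have a non-zero continuous
homomorphism to $\ZZ_p$. By density, a normal subgroup $\Lambda_0$ of finite index in $\Lambda$
would have a non-zero homomorphism $\chi$ to $\ZZ_p$. The representation of $\Lambda$ induced from
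$\left(\begin{smallmatrix}1&\chi\\0&1\end{smallmatrix}\right)$ preserves a lattice, and it is not
semisimple by Clifford's theorem. As $\OO[\Lambda]=\OO[\Gamma]$, this contradicts
Lemma~\ref{lem:semisimple}(3).
\end{proof}

The first part of the next lemma is essentially due to Ardakov~\cite{ardakov}, and the second is
Coleman's argument~\cite{coleman}.

\begin{lemma}\label{lem:normalizer}
Let $H$ be an open subgroup of $N_1$.
\begin{enumerate}
\item The centralizer of $H$ in $\Omega$ is $\OO$.
\item A unit of $\Omega$ of augmentation $1$ that normalizes $H$ lies in $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
View an element $z$ of the centralizer as an $\OO$-valued measure on $K$. Let $C=gN_r$ be a coset
not containing $1$, with $N_r\subseteq H$. The group $N_r$ acts on $C$ by conjugation without finite
orbits. Fix $a\geq 1$. The points of $C$ whose orbit in $Q_s$ has at most $p^a$ elements form closed
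sets, which decrease with $s$ and have empty intersection. So for large $s$ every orbit in $C/N_s$
has size divisible by $p^a$, and $z(C)\in p^a\OO$. Thus $z(C)=0$, and $z$ is supported at $1$.

For (2), let $z$ be such a unit and put $\alpha(h)=zhz^{-1}$. Let $H$ act on $Q_r$ by
$q\mapsto\alpha(h)qh^{-1}$. The coefficients of the image of $z$ in $\OO[Q_r]$ are constant on
orbits and have sum $1$. Orbits have $p$-power size, so there is a fixed point. By compactness there
is $g\in K$ with $ghg^{-1}=\alpha(h)$ for all $h\in H$. Then $g^{-1}z\in\OO$ by (1), and it has
augmentation $1$.
\end{proof}

\section{$p$-adic reconstruction}

This section contains the first part of the proof. We keep the notation of
Section~\ref{sec:bases}.

\begin{theorem}\label{thm:padic}
There is a unit $u\in\Omega^\times$ such that $u^{-1}\Lambda u$ is a dense subgroup of $K$.
\end{theorem}

The main difficulty is that the image of $\Lambda$ in $\OO[Q_r]^\times$ might be infinite. To
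exclude this we introduce an operator that detects it.

\begin{definition}
Let $\mathfrak s$ be the quotient of $\mathfrak l$ by its solvable radical. Choose
$x_1,\ldots,x_d\in L\cap(1+J)$ such that the tangent vectors $X_i$ of the one-parameter subgroups
$t\mapsto x_i^t$ form a basis of $\mathfrak l$. Choose $a_{ij}\in\QQ_p$ such that
$\sum a_{ij}X_iX_j$ maps to the Casimir element of the Killing form of $\mathfrak s$. On any Banach
$\Omega$-module on which the series $\log x_i=-\sum_{m\geq1}(1-x_i)^m/m$ converge, the Casimir
operator of $\Lambda$ is
\[
c=\sum_{i,j}a_{ij}\log(x_i)\log(x_j).
\]
\end{definition}

\begin{lemma}\label{lem:casimir}
Let $V$ be a continuous finite dimensional $E$-representation of $K$. Then $c$ is defined on $V$ and
commutes with $K$. If $c=0$ on $V$, then $L$ acts on $V$ through a finite group.
\end{lemma}
\begin{proof}
The action of $K$ preserves a lattice, so it extends to $\Omega$ and gives a continuous action of
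$L$. Each $x_i-1$ acts topologically nilpotently, and $\log x_i$ is the action of $X_i$.

By Lemma~\ref{lem:semisimple}(2), $V$ is semisimple over $K$. The groups $K$, $\Gamma$, $\Lambda$
and $L$ all have the same invariant subspaces. The $\mathfrak l$-socle of $V$ is $L$-stable, so it
has an $L$-stable complement, which must be zero. Thus $V$ is semisimple over $\mathfrak l$. The
radical of a perfect Lie algebra acts by zero on every finite dimensional simple module. So
$\mathfrak l$ acts through $\mathfrak s$, and $c$ is the action of the Casimir element of
$\mathfrak s$.

That element is fixed by all automorphisms of $\mathfrak s$. Therefore $c$ commutes with $L$, hence
with $\OO[\Lambda]=\OO[\Gamma]$, and hence with $K$. Finally, the Casimir element is invertible on
every non-trivial simple module. If $c=0$, then $\mathfrak l$ acts by zero, and an open subgroup of
$L$ acts trivially.
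\end{proof}

Let $K$ act on functions on $K$ by right translation. We will need $c$ on locally analytic
functions.

\begin{lemma}\label{lem:banach}
There is an increasing sequence of $E$-Banach spaces of functions on $K$, each stable under left and
right translation, whose union is the space of locally analytic functions. On each of them $c$ is a
bounded operator that commutes with both left and right translation.
\end{lemma}
\begin{proof}
Write elements of $N_r$ as $y=1+p^rX$. The entries $t$ of $X$ other than $X_{nn}$ identify $N_r$
with $\ZZ_p^{n^2-1}$. Solving $\det y=1$ shows that $X_{nn}$ lies in the ring
$\ZZ_p\langle t\rangle$ of restricted power series. Let $B_r$ consist of the functions $f:K\to\OO$
such that $y\mapsto f(gy)$ is given by an element of $\OO\langle t\rangle$ for every $g\in K$.
Translation by $N_r$ and conjugation by $K$ act on $X$ by affine maps with coefficients in $\ZZ_p$.
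So $B_r$ is a direct sum of $|Q_r|$ copies of $\OO\langle t\rangle$, and it is stable under left and
right translation. Our spaces are the $B_r[1/p]$.

Right translation by $N_{r+s}$ does not change $X$ modulo $p^s$, so it is trivial on $B_r/p^sB_r$.
Hence $\Omega$ acts on $B_r$, commuting with left translation, and $J^{m_0}B_r\subseteq pB_r$ for
some $m_0$. The operator $(1-x_i)^m$ then has norm at most $|p|^{\lfloor m/m_0\rfloor}$. So
$\log x_i$ converges in operator norm, and $c$ is bounded and commutes with left translation.

Consider the functions $f$ such that every $f(gy)$ is a polynomial of degree at most $D$ in the
entries of $X$. They form a finite dimensional subrepresentation of $B_r[1/p]$, and the union of
these over $D$ is dense. By Lemma~\ref{lem:casimir}, $c$ commutes with right translation on each of
them, and so on $B_r[1/p]$.
\end{proof}

The next proof rests on the principle that a conjugation invariant locally analytic distribution is
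supported on the center, for which see Kohlhaase~\cite{kohlhaase}. We prove the case that we need.

\begin{proposition}\label{prop:finite}
For every $r$, the image of $L$ in $\OO[Q_r]^\times$ is finite.
\end{proposition}
\begin{proof}
Put $\delta(f)=(cf)(1)$. On each space of Lemma~\ref{lem:banach}, the functional $\delta$ is
invariant under conjugation by $K$. Its value on a locally constant function does not depend on the
space used, because such a function lies in a finite dimensional subrepresentation.

Fix $g\neq 1$ in $K$. Choose $Y\in p\,\mathfrak{sl}_n(\ZZ_p)$ with $\Ad(g)Y\neq Y$, and let
$y_s=\exp(sY)$ for $s\in\ZZ_p$. The curve $s\mapsto y_sgy_s^{-1}$ has non-zero tangent vector at
$s=0$. Let $\Sigma$ be a small analytic hypersurface through $g$ transverse to it. By the inverse
function theorem, after shrinking $\Sigma$, the map $(s,\sigma)\mapsto y_s\sigma y_s^{-1}$ identifies
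some $p^j\ZZ_p\times\Sigma$ with a neighborhood $U_0$ of $g$. The first coordinate is a locally
analytic function $\tau$ on $U_0$ with
\[
\tau(y_szy_s^{-1})=\tau(z)+s\qquad(z\in U_0,\ s\in p^j\ZZ_p).
\]
Let $U\subseteq U_0$ be compact and open. Choose $s\neq 0$ in $p^j\ZZ_p$ so small that conjugation
by $y_s$ preserves $U$. The locally analytic function $h=s^{-1}\tau\cdot 1_U$ satisfies
\[
h(y_szy_s^{-1})-h(z)=1_U(z)\qquad(z\in K).
\]
Invariance of $\delta$ gives $\delta(1_U)=0$.

It follows that $\delta$ kills every locally constant function that vanishes at $1$. It also kills
the constants, because the $x_i$ have augmentation $1$. So it kills all locally constant functions.
As $c$ commutes with left translation, $c=0$ on the space of functions on $Q_r$. This space is a
faithful $\OO[Q_r]$-module, and Lemma~\ref{lem:casimir} finishes the proof.
\end{proof}

We can now follow the method used for finite groups by Weiss~\cite{weiss}, and by Roggenkamp and
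Scott for groups with a self-centralizing normal $p$-subgroup (see~\cite{hertweck-units}).

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Let $P$ be the kernel of $L\to\OO[Q_1]^\times$. It is a finitely generated pro-$p$ group, normal in
$L$, and its index $e$ is finite by Proposition~\ref{prop:finite}.

Fix $r$, and put $A=\OO[Q_r]$ and $N=N_1/N_r$. The image $P_r$ of $P$ in $A^\times$ is a finite
$p$-group. Let $P_r\times N$ act on $A$ by $(x,y)a=xay^{-1}$. Then $A$ is free over $\OO[N]$, and
$P_r$ acts trivially on $A^N\cong\OO[Q_1]$. By Theorem~\ref{thm:weiss}, $A$ has a basis $\mathcal B$
permuted by $P_r\times N$. The group $N$ acts freely on $\mathcal B$. The group $P_r$ fixes the sum
of each $N$-orbit, so it preserves each $N$-orbit. Picking $b\in\mathcal B$, we obtain a homomorphism
$\theta:P\to N$ with $xb=b\,\theta(x)$.

Since $\Lambda$ spans $A$, the left $\OO[P_r]$-module $A$ is generated by $e$ elements. So $P_r$ has
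at most $e$ orbits on $\mathcal B$, and in particular $[N:\theta(P)]\leq e$.

Let $\pr:A\to\OO[N]$ be the map that discards the group elements outside $N$. Let $\pi:A\to\OO[N]$
send $by$ to $y$ for $y\in N$, and send the other elements of $\mathcal B$ to $0$. Like every right
$\OO[N]$-linear map $A\to\OO[N]$, it has the form $\pi(a)=\pr(b'a)$ for a unique $b'\in A$. From
$\pi(xa)=\theta(x)\pi(a)$ we get $b'x=\theta(x)b'$. To summarize, for all $x\in P$,
\begin{equation}\label{eq:triple}
xb=b\,\theta(x),\qquad b'x=\theta(x)\,b',\qquad\pr(b'b)=1,\qquad[N:\theta(P)]\leq e.
\end{equation}

For each $r$ the triples $(\theta,b,b')$ satisfying~\eqref{eq:triple} form a non-empty compact set,
and these sets form an inverse system. A point of the limit consists of a continuous homomorphism
$\theta:P\to N_1$ with open image $H$, and elements $b,b'\in\Omega$ satisfying the same equations.
The product $b'b$ commutes with $H$, so it is a scalar by Lemma~\ref{lem:normalizer}(1). The third
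equation gives $b'b=1$. Then also $bb'=1$, as this holds in each $\OO[Q_r]$.

Put $u=b$. We have $u^{-1}Pu=H$, so $u^{-1}Lu$ normalizes $H$. By Lemma~\ref{lem:normalizer}(2) it is
contained in $K$. The subgroup $u^{-1}\Lambda u$ spans every $\OO[Q_r]$, so it is dense.
\end{proof}

\section{Arithmetic reconstruction}

We now return from $K$ to the discrete group. For a subgroup $G$ of $K$, write $\widetilde G$ for its
preimage in $\SL_n(\ZZ_p)$.

\begin{theorem}\label{thm:arithmetic}
Let $n\geq 3$, let $\Gamma$ have finite index in $\PSL_n(\ZZ)$, and suppose that
$k[\Lambda]\cong k[\Gamma]$ as algebras over a field $k$ of characteristic zero. Then
$\Lambda\cong\Delta/\mu$ for a subgroup $\Delta\supseteq\mu$ of finite index in $\SL_n(\ZZ)$.
Moreover, the same characteristic polynomials occur in $\Delta$ and in $\widetilde\Gamma$.
\end{theorem}

By Proposition~\ref{prop:spread} we may keep the notation of the last two sections.
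Theorem~\ref{thm:padic} gives an injection $\iota:\Lambda\to K$, $\iota(\lambda)=u^{-1}\lambda u$.
To compare $\iota(\Lambda)$ with $\Gamma$ we use the decomposition~\cite{burghelea}
\[
\HH_d(F[G])=\bigoplus_{[g]}\Hoh_d(C_G(g),F)
\]
over the conjugacy classes of a group $G$. A homomorphism $f:G\to G'$ sends the summand of $g$ to
the summand of $f(g)$, by the map induced from $C_G(g)\to C_{G'}(f(g))$.

\begin{proposition}\label{prop:hochschild}
\begin{enumerate}
\item Let $\gamma\in\Gamma$, and suppose that the restriction map
$\Hoh^d_{\mathrm{cont}}(C_K(\gamma),F)\to\Hoh^d(C_\Gamma(\gamma),F)$ is non-zero. Then there is
$\lambda\in\Lambda$ such that $\iota(\lambda)$ is conjugate to $\gamma$ in $K$ and
$\Hoh_d(C_\Lambda(\lambda),F)\neq 0$.
\item The groups $\Gamma$ and $\iota(\Lambda)$ meet the same conjugacy classes of $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
The algebra $F[\Lambda]=F[\Gamma]$ has two maps to $F[Q_r]$, one induced by $\iota$ and one by the
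inclusion of $\Gamma$. They differ by an inner automorphism, so they agree on Hochschild homology.

Choose $z\in\Hoh_d(C_\Gamma(\gamma),F)$ that pairs non-trivially with a continuous class of
$C_K(\gamma)$. This group is the inverse limit of the finite groups $C_{Q_r}(\gamma)$, so the class
is pulled back from $C_{Q_r}(\gamma)$ for all large $r$~\cite[I.2.2]{serre}. For those $r$, the
image of $z$ in $\HH_d(F[Q_r])$ is a non-zero element of the summand of $\gamma$.

Now decompose $z$ with respect to $\Lambda$. It is a \emph{finite} sum of non-zero classes
$z_j\in\Hoh_d(C_\Lambda(\lambda_j),F)$. For each large $r$, some $\iota(\lambda_j)$ must be conjugate
to $\gamma$ in $Q_r$. One index $j$ works for infinitely many $r$, and by compactness
$\iota(\lambda_j)$ is conjugate to $\gamma$ in $K$. This proves (1). For (2), apply the same argument
with $d=0$, once as it stands and once with the two groups exchanged.
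\end{proof}

Part (1) will produce unipotent elements, to which we apply a criterion due to
Venkataramana~\cite{venkataramana}. We include a proof of the two cases that we use. It depends on
the theorem of Tits~\cite{tits} that, for $n\geq3$ and $m\geq 1$, the $m$th powers of the elementary
matrices generate a subgroup of finite index in $\SL_n(\ZZ)$.

Given $\Delta\subseteq\SL_n(\ZZ)$, call a matrix $Y\in\mathrm M_n(\QQ)$ with $Y^2=0$ admissible if
$1+mY\in\Delta$ for some integer $m\geq 1$. In a subspace of $\mathrm M_n(\QQ)$ on which all products
vanish, the admissible matrices form a $\QQ$-subspace. For a vector $v$ and a linear form $\xi$,
write $v\otimes\xi$ for the map $w\mapsto\xi(w)v$.

\begin{proposition}\label{prop:unipotent}
A Zariski dense subgroup $\Delta\subseteq\SL_n(\ZZ)$ has finite index if either of the following
holds:
\begin{enumerate}
\item there are $v\neq0$ and independent linear forms $\xi_1,\xi_2$ vanishing on $v$ such that both
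$v\otimes\xi_i$ are admissible;
\item $n\geq 4$, and $\nu^{n-2}$ and $\nu^{n-1}$ are admissible for some nilpotent
$\nu\in\mathrm M_n(\QQ)$ of rank $n-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (1), and let $W\subseteq v^\perp$ be the space of forms $\xi$ such that $v\otimes\xi$ is
admissible. Suppose $W\neq v^\perp$, and choose $w\notin\QQ v$ killed by $W$. For $g\in\SL_n(\QQ)$
put
\[
\xi_g=\xi_1(g^{-1}v)\,\xi_2g^{-1}-\xi_2(g^{-1}v)\,\xi_1g^{-1}.
\]
The conditions $\xi_g(w)\neq 0$ and $\xi_1(gv)\neq 0$ are open and non-empty, so both hold for some
$g\in\Delta$. Then $gv\otimes\xi_g$ is admissible, say $t=1+m\,gv\otimes\xi_g\in\Delta$. As
$\xi_g(v)=0$, the element $t$ fixes $v$, and so it preserves $W$. Thus $W$ contains
$\xi_1t-\xi_1=m\,\xi_1(gv)\,\xi_g$, which contradicts $\xi_g(w)\neq0$. So $W=v^\perp$.

The same holds for every vector in $\Delta v$, and we can choose a basis of $\QQ^n$ among these
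vectors. With respect to that basis, $\Delta$ contains a power of every elementary matrix. By Tits's
theorem it contains a group commensurable with $\SL_n(\ZZ)$, so it has finite index.

Now assume (2). In a suitable basis of $\QQ^n$,
\[
\nu^{n-1}=e_1\otimes e_n^*,\qquad\nu^{n-2}=e_1\otimes e_{n-1}^*+e_2\otimes e_n^*.
\]
These lie in $S=\langle e_1,e_2\rangle\otimes\langle e_{n-1}^*,e_n^*\rangle$, on which all products
vanish because $n\geq 4$. We show that all of $S$ is admissible, which gives (1).

Let $g\in\Delta$ be such that $v=ge_1$ and $\xi=e_n^*g^{-1}$ satisfy $\xi(e_1)e_n^*(v)\neq0$. Put
\[
a=\frac{\xi(e_2)}{\xi(e_1)},\qquad b=\frac{e_{n-1}^*(v)}{e_n^*(v)},\qquad
w=e_2-ae_1,\qquad\eta=e_{n-1}^*-be_n^*.
\]
The matrix $X=e_1\otimes\eta+w\otimes e_n^*=\nu^{n-2}-(a+b)\nu^{n-1}$ is admissible. Choose
$t=1+m'\,v\otimes\xi\in\Delta$ with $m'\geq1$. Then $tw=w$ and $\eta t=\eta$, so
\[
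X'=tXt^{-1}=te_1\otimes\eta+w\otimes e_n^*t^{-1}.
\]
With $\kappa=m'\xi(e_1)e_n^*(v)\neq0$, we find $XX'=\kappa\,w\otimes\eta=-X'X$, and all triple
products of $X$ and $X'$ vanish. The commutator of $1+mX$ and $1+mX'$ is therefore
$1+2m^2\kappa\,w\otimes\eta$. Hence $w\otimes\eta$ is admissible.

The rational map $g\mapsto(a,b)$ from $\SL_n$ to the affine plane is dominant, as one sees by taking
$\xi=e_1^*+ae_2^*$ and $v=be_{n-1}+e_n$. So the pairs $(a,b)$ coming from $\Delta$ are Zariski dense.
The coordinates of $w\otimes\eta$ in $S$ are $1,-a,-b,ab$, so these matrices span $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
Let $\Delta=\widetilde{\iota(\Lambda)}$, a dense subgroup of $\SL_n(\ZZ_p)$. By
Proposition~\ref{prop:hochschild}(2), it meets the same conjugacy classes of $\SL_n(\ZZ_p)$ as
$\widetilde\Gamma$. This gives the statement on characteristic polynomials. It also shows that
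$\Delta$ has integer traces and contains a transvection.

Choose a basis $\lambda_1,\ldots,\lambda_{n^2}$ of $\mathrm M_n(\QQ_p)$ inside $\Delta$. The dual
basis $\lambda_i^*$ for the trace form lies in the $\QQ$-span of the $\lambda_i$, and every
$\lambda\in\Delta$ equals $\sum\tr(\lambda\lambda_i)\lambda_i^*$. So the $\ZZ$-span of $\Delta$ is an
order in a $\QQ$-algebra $B$ with $B\otimes\QQ_p=\mathrm M_n(\QQ_p)$. Since $B$ contains a matrix of
rank one, it is split. After conjugating by an element of $\GL_n(\QQ_p)$ we may assume that
$B=\mathrm M_n(\QQ)$ and that the order preserves $\ZZ^n$. Then $\Delta$ is a Zariski dense subgroup
of $\SL_n(\ZZ)$.

It remains to bound the index. We use two standard facts about a finitely generated torsion-free
nilpotent group. Its cohomology with coefficients in $F$ agrees with that of its pro-$p$ completion,
and the top degree in which it is non-zero is the Hirsch length.

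Suppose that $n\geq4$. Let $\nu_0$ be the nilpotent Jordan block, and let
$\gamma=1+M\nu_0\in\Gamma$. Then $C_K(\gamma)=1+\nu_0\ZZ_p[\nu_0]$. As $p\nmid M$, this is the
pro-$p$ completion of the subgroup $1+M\nu_0\ZZ[\nu_0]\cong\ZZ^{n-1}$ of $C_\Gamma(\gamma)$. So
Proposition~\ref{prop:hochschild}(1) applies with $d=n-1$. It gives $1+\nu\in\Delta$, with $\nu$
nilpotent of rank $n-1$, whose centralizer in $\Delta/\mu$ has non-zero homology in degree $n-1$.
This centralizer is the free abelian group $\Delta\cap(1+\nu\QQ[\nu])$, which must therefore have
rank $n-1$. Hence every element of $1+\nu\QQ[\nu]\cong\QQ^{n-1}$ has a positive power in $\Delta$,
and Proposition~\ref{prop:unipotent}(2) applies.

Suppose that $n=3$. Let $U$ be the group of upper unitriangular matrices, and let
$\gamma=1+Me_1\otimes e_3^*$. Then $C_K(\gamma)=U(\ZZ_p)\rtimes\ZZ_p^\times$, where $a\in\ZZ_p^\times$
stands for $\mathrm{diag}(a,a^{-2},a)$. This element scales the three root groups by $a^3$, $a^{-3}$
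and $1$, so it acts trivially on $\Hoh^3_{\mathrm{cont}}(U(\ZZ_p),F)=F$. The group $\ZZ_p^\times$ has
$p$-cohomological dimension $1$. By the Hochschild--Serre spectral sequence, the map
\[
\Hoh^3_{\mathrm{cont}}(C_K(\gamma),F)\to\Hoh^3_{\mathrm{cont}}(U(\ZZ_p),F)=\Hoh^3(U\cap\Gamma(M),F)
\]
is onto. So Proposition~\ref{prop:hochschild}(1) applies with $d=3$. It gives a transvection in
$\Delta$ whose centralizer in $\Delta$ has non-zero third homology. In a suitable rational basis
this centralizer consists of upper triangular matrices with diagonal $(a,a^{-2},a)$, and $a=\pm1$ by
integrality. So it contains $\Delta\cap U(\QQ)$ with index at most $2$. As $p$ is odd,
$\Hoh_3(\Delta\cap U(\QQ),F)\neq0$. Thus $\Delta\cap U(\QQ)$ has Hirsch length $3$, every element of
$U(\QQ)$ has a positive power in $\Delta$, and Proposition~\ref{prop:unipotent}(1) applies.
\end{proof}

\section{The isomorphism problem}

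What is left of Theorem~\ref{thm:main} is a statement about subgroups of $\SL_n(\ZZ)$. Its proof
uses a theorem of McLaughlin~\cite{mclaughlin1,mclaughlin2}: for a prime $\ell$, an irreducible
subgroup of $\SL_n(\FF_\ell)$ generated by transvections either is $\SL_n(\FF_\ell)$ or preserves a
non-degenerate alternating form.

\begin{theorem}\label{thm:polynomials}
Let $n\geq3$, and let $\Delta$ have finite index in $\SL_n(\ZZ)$. Suppose that every monic polynomial
in $\ZZ[x]$ of degree $n$ with constant term $(-1)^n$ is the characteristic polynomial of an element
of $\Delta$. Then $\Delta=\SL_n(\ZZ)$.
\end{theorem}
\begin{proof}
We show that $\Delta$ surjects onto $\SL_n$ modulo primes, then modulo prime powers, and then modulo
all integers. Fix a prime $\ell$, and let $G$ be the image of $\Delta$ in $\SL_n(\FF_\ell)$.

For $m\geq2$, the group of elements of norm $1$ in $\FF_{\ell^m}$ is cyclic of order greater than
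$\ell^{m-1}$, so a generator lies in no proper subfield. Hence there is a monic irreducible
polynomial over $\FF_\ell$ of degree $m$ with constant term $(-1)^m$. Taking $m=n$ shows that $G$ is
irreducible. Also, $G$ contains an element $y$ whose characteristic polynomial is the product of a
linear factor $x-a$ and an irreducible factor of degree $n-1$. The only proper non-zero subspaces
stable under $y$ are a line and a complementary hyperplane.

Next, $G$ contains a transvection. If $n\geq4$, take $\lambda\in\Delta$ with characteristic
polynomial $(x^2-(2+\ell)x+1)f(x)$, where $f$ is irreducible modulo $\ell$. The two factors are
coprime modulo $\ell$, so they split $\ZZ_\ell^n$ into two summands. On the summand of rank two,
$\lambda-1$ has determinant $-\ell$, so modulo $\ell$ it is nilpotent of rank one. Therefore
$\lambda^{\ell^{n-2}-1}$ reduces to a transvection. If $n=3$ and $\ell$ is odd, use
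$(x^2+(2+\ell)x+1)(x-1)$ in the same way and take $\lambda^2$. If $n=3$ and $\ell=2$, use
$(x-1)^3+2x$. Then $\lambda-1$ is nilpotent of rank two modulo $2$, and again $\lambda^2$ reduces to a
transvection.

Let $T$ be the normal subgroup of $G$ generated by its transvections. By Clifford's theorem,
$\FF_\ell^n$ is a sum of $G$-conjugate simple $T$-modules. A transvection acts non-trivially on
exactly one summand. So the summands are pairwise non-isomorphic and have dimension at least $2$, and
$G$ permutes them. Suppose that there are $m\geq2$ of them. No sum of them has dimension $1$ or $n-1$,
so $y$ permutes them cyclically. The characteristic polynomial of $y$ is then a polynomial in $x^m$,
and hence is divisible by $x^m-a^m$. This is impossible, since $2\leq m\leq n/2<n-1$. So $T$ is
irreducible. It is absolutely irreducible, because its endomorphism field preserves the line
$\mathrm{im}(t-1)$ of any transvection $t\in T$.

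If $T$ preserved a non-degenerate alternating form, that form would be unique up to a scalar, and
$y$ would be a similitude. The orthogonal space of the stable line of $y$ would be a stable hyperplane
containing that line, and there is none. By McLaughlin's theorem, $G=\SL_n(\FF_\ell)$.

For $r\geq1$, let $\mathfrak g_r\subseteq\mathfrak{sl}_n(\FF_\ell)$ consist of the reductions of the
matrices $X$ with $1+\ell^rX\in\Delta\cap\Gamma(\ell^r)$. It is a subspace stable under conjugation
by $\SL_n(\FF_\ell)$. We claim that $\mathfrak g_1$ contains a non-scalar matrix. Let $R$ be the
unramified extension of $\ZZ_\ell$ of degree $n$, and let $\omega\in R$ be the Teichm\"uller lift of
an element of norm $1$ generating the field $\FF_{\ell^n}$. As $n\geq3$, there is $\beta\in R$ whose
reduction has trace zero and does not lie in $\FF_\ell$. Then $\omega(1+\ell\beta)$ has norm $1$
modulo $\ell^2$, so some $\lambda\in\Delta$ has the same characteristic polynomial modulo $\ell^2$.
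This gives a ring homomorphism $R/\ell^2\to\mathrm M_n(\ZZ/\ell^2)$ sending $\omega(1+\ell\beta)$ to
$\lambda$, and hence sending $1-\ell\beta$ to $\lambda^{\ell^n-1}$. Its reduction modulo $\ell$ is
injective, which proves the claim.

Let $X\in\mathfrak g_1$ be non-scalar. Choose a vector $v$ with $v$ and $Xv$ independent, a form
$\xi\neq0$ vanishing on both, and a form $\eta$ with $\eta(v)=0$ and $\eta(Xv)=1$. Then
\[
\bigl(\Ad(1+v\otimes\xi)-1\bigr)X=v\otimes\xi X-Xv\otimes\xi,
\]
and applying $\Ad(1+v\otimes\eta)-1$ to this gives $-v\otimes\xi$. The nilpotent matrices of rank one
are all conjugate under $\SL_n(\FF_\ell)$, and they span $\mathfrak{sl}_n(\FF_\ell)$. So
$\mathfrak g_1=\mathfrak{sl}_n(\FF_\ell)$. This Lie algebra is perfect, and
$[\mathfrak g_1,\mathfrak g_r]\subseteq\mathfrak g_{r+1}$. By induction, $\Delta$ surjects onto every
$\SL_n(\ZZ/\ell^r)$.

Finally, $\SL_n(\ZZ/\ell^r)$ is perfect, so its only simple quotient is $\PSL_n(\FF_\ell)$. These
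simple groups are non-isomorphic for different $\ell$. By Goursat's lemma, $\Delta$ surjects onto
$\SL_n(\ZZ/m)$ for every $m$. By Theorem~\ref{thm:csp} it contains some $\Gamma(m)$, so it is all of
$\SL_n(\ZZ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:arithmetic} with $\Gamma=\PSL_n(\ZZ)$. Companion matrices show that the
resulting group $\Delta$ satisfies the hypothesis of Theorem~\ref{thm:polynomials}. Hence
$\Lambda\cong\SL_n(\ZZ)/\mu$. For the integral statement, tensor with $\QQ$.
\end{proof}

\section{Concluding remarks}

\begin{enumerate}
\item
For a proper subgroup $\Gamma$ of finite index, Theorem~\ref{thm:arithmetic} recovers the
commensurability class and the set of characteristic polynomials. We have not shown that it recovers
$\Gamma$ itself. The proof works at a prime not dividing the level, and it sees the other primes only
through conjugacy classes.

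\item
Characteristic zero is essential to the method, both for the Casimir operator and for Weiss's
theorem. We do not know whether $\FF_p[\PSL_n(\ZZ)]$ determines the group.

\item
Theorem~\ref{thm:main} assumes no compatibility with the involution or with any norm. It contains the
case of Connes's problem in which the isomorphism of von Neumann algebras carries one group algebra
onto the other, but it does not settle that problem. Finiteness of supports is used twice: to pass to
$p$-adic coefficients in Proposition~\ref{prop:spread}, and to isolate a single conjugacy class in
Proposition~\ref{prop:hochschild}.
\end{enumerate}

\end{document}
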